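# Shorter Quantum Gate Sequences via Phase Symmetry and Seeded Amplification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lower the Solovay–Kitaev exponent for inverse-closed universal gate sets in $SU(d)$. For precision $2^{-n}$, the best general word lengths known are $O(n^{1.4404\ldots+\delta})$ (Kuperberg) and, for one qubit, $O(n^{1.1374\ldots+\delta})$ (Yehuda). For every gate set with a phase symmetry, including the qubit Clifford group extended by arbitrary further gates, we give a deterministic polynomial-time compiler with word length $n\,2^{O(\sqrt{\log n})}$. Its exponent, one, is optimal. For an arbitrary gate set we reduce the known exponent $\alpha$ to $\alpha-(\alpha-1)/(d^2-d+1)$, which is $1.0916\ldots$ for a qubit and $1.3775\ldots$ for a qutrit. This second compiler runs in polynomial time after a subexponential precomputation that does not depend on the target. In both settings, mixing a bounded number of words makes the residual error exactly depolarizing.

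## 1 Introduction

A fault-tolerant quantum computer offers finitely many gates, so other unitaries must be approximated by words in those gates. By the Solovay–Kitaev theorem, any universal gate set reaches precision $\varepsilon=2^{-n}$ with words of length $O(n^c)$. Counting words shows that $c\ge1$.

Dawson and Nielsen [1] obtain $c\approx3.97$, and Kitaev, Shen and Vyalyi [2] obtain every $c>3$. Kuperberg [3] lowered the threshold to $1.4404\ldots$. Kotukh's Stochastic Commutator Synthesis (SCS) [4] states the same bound for a randomized recursion designed to make the residual error incoherent. Yehuda [5] has since reached $1.1374\ldots$ for $d=2$. To our knowledge, no smaller exponents are known for general gate sets, even for the existence of approximating words.

More is known for special gates. If all entries are algebraic, words of length $O(n)$ exist [6, 7], but the proof gives no efficient way to find them. For Clifford+T and some other arithmetic gate sets, length $O(n)$ is reached either with ancillas [8] or under number-theoretic hypotheses [9].

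We make three contributions.

**Exponent one in polynomial time.** A single exact phase gate, such as $S=\mathrm{diag}(1,i)$, suffices for word length $n^{1+o(1)}$. The other gates are arbitrary, and no ancillas or conjectures are used (Theorem 1).

**A smaller exponent for every gate set.** In each dimension we go strictly below the exponents of [3, 4, 5], using a reusable table of short words (Theorem 2).

**Exactly depolarizing error.** At the same asymptotic length, the coherent part of the error can be removed entirely (Theorem 3).

Section 2 collects the background. Section 3 gives the method and all proofs. Sections 4 and 5 compare the bounds and discuss their limits, and Section 6 concludes. The work is theoretical and reports no experiments.

## 2 Background

### 2.1 Solovay–Kitaev algorithms and their steps

Fix $d\ge2$ and a finite set $G=G^{-1}\subset SU(d)$ generating a dense subgroup $\Gamma$. Gates given in $U(d)$ are rescaled to determinant one. We assume that the gates and the target can be computed to $n$ bits in time $\mathrm{poly}(n)$. Constants may depend on $G$, and an algorithm may store a fixed finite amount of data about $G$.

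We write $|\cdot|$ for the Frobenius norm, $\|\cdot\|$ for the operator norm, and $[g,h]=ghg^{-1}h^{-1}$. Logarithms of numbers are to base 2. The *depth* of a unitary $g$ is
$$\nu(g)=-\log|g-I|.$$

Kuperberg [3] divides compilation into two tasks: producing *steps*, which are words of prescribed depth, and aiming them by conjugation. The first task determines the exponent. Elkasapy's words [10] multiply depth by the golden ratio whenever their length doubles. Yehuda's qubit words [5] multiply it by the tribonacci constant, which also appears in the inverse-free compiler of Bouland, Shyaka and Zhang [11].

Accordingly, let $\lambda=(1+\sqrt5)/2$ if $d\ge3$, and let $\lambda$ be the real root of $\lambda^3=\lambda^2+\lambda+1$ if $d=2$. The exponent to beat is
$$\alpha=\log_\lambda2=\begin{cases}1.13746\ldots,&d=2,\\1.44042\ldots,&d\ge3.\end{cases}$$

### 2.2 Uniform growth and polynomial inequalities

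Theorem 2 uses four known results. The *height* of an integer polynomial is the logarithm of its largest absolute coefficient.

**(A) Strong Tits alternative** (Breuillard [12]). There is $N=N(d)$ with the following property. If $x,y\in GL_d(\mathbb C)$ generate a group that is not virtually solvable, then two words of length at most $N$ in $x^{\pm1},y^{\pm1}$ freely generate a free group.

**(B) Mal'cev–Platonov lemma** (see [13, Appendix B]). A virtually solvable subgroup of $GL_d(\mathbb C)$ has a triangularizable subgroup whose index is bounded in terms of $d$. Let $J$ be the factorial of this bound. Then $\mathrm{tr}[x^J,y^J]=d$ whenever $\langle x,y\rangle$ is virtually solvable.

**(C) Arithmetic Nullstellensatz** (a special case of [14, Theorem 0.1]). Fix an affine variety $V$ over $\mathbb Q$ of pure dimension $k$. Suppose that at most $k+1$ integer polynomials $f_i$, of degree and height at most $m\ge1$, have no common zero on $V$. Then $\sum g_if_i$ equals a nonzero integer on $V$, for some integer polynomials $g_i$ of degree and height $O_V(m^{k+1})$.

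**(D) Remez inequality** (Brudnyi–Ganzburg [15]). Let $p\neq0$ be a real polynomial of degree at most $m$ on a cube $\Omega\subset\mathbb R^D$. The set where $|p|\le\eta\sup_\Omega|p|$ has relative volume at most $4D\eta^{1/m}$.

### 2.3 Randomized synthesis

Randomized compiling [16] twirls errors into Pauli noise. Campbell [17] and Hastings [18] showed that mixing different approximations suppresses synthesis error quadratically. Yoshioka et al. [19] choose mixtures of single-qubit circuits, aimed at slightly shifted targets, so that the remaining error has a prescribed form. Theorem 3 carries out this idea for all $d$ and $G$.

## 3 Seeded Step Synthesis

The amplifiers of Section 2.1 lose efficiency at every doubling, because $\lambda<2$. We counter this in two ways. An exact phase gate permits amplification with no loss. Without one, we begin from a word whose depth is already proportional to its length, so that fewer doublings are needed. The compiler has four stages.

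**Stage 1 — Seed Table.** *For each $m$ up to a budget $M$, store a word of length $O(m)$ whose depth is at least $m$ and at most a fixed power of $m$. This stage is skipped when a phase symmetry is available.*

**Stage 2 — Amplification.** *Produce steps of any required depth, either from a seed or by iterating with the phase gate.*

**Stage 3 — Recursive Aiming.** *Cancel the current error with $2d-2$ conjugates of a step and its inverse. Compile the conjugators recursively, at much lower precision.*

**Stage 4 — Mixing.** *Compile a bounded number of targets near $U$, and solve a linear system for their probabilities.*

A *phase symmetry* of $G$ is a unitary $R=I+(\zeta-1)P$ with $R\Gamma R^{-1}=\Gamma$, where $P\ne0,I$ is an orthogonal projection and $\zeta$ is a root of unity of even order at least 4. The condition $R\Gamma R^{-1}=\Gamma$ is automatic if $R$ is a word in the gates up to a scalar. Thus every universal gate set on a fixed number of qubits that contains $S$ on one qubit has a phase symmetry. So do Fibonacci anyon braids, whose generators have two eigenvalues with ratio of order 10.

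**Theorem 1 (Near-Linear Word Length).** *Suppose that $G$ has a phase symmetry. A deterministic algorithm, given $U\in SU(d)$ and $n\ge2$, finds in time $\mathrm{poly}(n)$ a word $w$ over $G$ of length $n\,2^{O(\sqrt{\log n})}$ with $|w-U|\le2^{-n}$.*

**Theorem 2 (Word-Length Bound for All Gate Sets).** *Let $G$ be arbitrary, $q=d^2-d+1$, and $1\le M\le n^{1/q}$. A table independent of the target can be computed in time $2^{O(M)}$. Given this table and $U\in SU(d)$, a deterministic algorithm finds in time $\mathrm{poly}(n)$ a word $w$ of length $O(n^\alpha/M^{\alpha-1})$ with $|w-U|\le2^{-n}$. In particular, $M=n^{1/q}$ gives length*
$$O\big(n^{\alpha-(\alpha-1)/q}\big).$$
*For Haar-almost every pair in $SU(d)^2$ and every $G$ containing that pair, the same holds with $q=2$. For algebraic gates, a table computed in time $2^{O(n)}$ gives length $n\,2^{O(\sqrt{\log n})}$.*

**Theorem 3 (Exactly Depolarizing Error).** *In either setting, let $\varepsilon=2^{-n}$. Within the same asymptotic length and time bounds, one can find $O_d(1)$ words $w_i$ with $|w_i-U|\le\varepsilon$ and probabilities $\pi_i$ such that, for every state $\rho$,*
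$$\sum_i\pi_i\,w_i\rho w_i^\dagger=(1-p)\,U\rho U^\dagger+p\,I/d.$$
*Here $p\le\varepsilon^2$ does not depend on $U$. The $\pi_i$ can be computed to $n'$ bits in time $\mathrm{poly}(n,n')$.*

### 3.1 From steps to approximations

This subsection is a version of Kuperberg's "zigzag golf" [3], analyzed without a loss of $n^\delta$.

**Lemma 1.** *There are a constant $C_0$ and a finite set $\mathcal F$ of words such that, whenever $C_0\le\nu(g),\nu(h)<\infty$ for $g,h\in SU(d)$, some $u\in\mathcal F$ satisfies*
$$\big|\nu([g,uhu^{-1}])-\nu(g)-\nu(h)\big|\le C_0.$$

*Proof:* For all unitaries $g,h$,
$$|[g,h]-I|=|(g-I)(h-I)-(h-I)(g-I)|\le2\,|g-I|\,|h-I|.$$
For the reverse bound, take unit vectors $X,Y\in\mathfrak{su}(d)$. This Lie algebra is simple, so the conjugates of $Y$ span it and one of them fails to commute with $X$. By density and compactness, there are a finite $\mathcal F$ and $c>0$ such that, for all such $X,Y$, the Lie bracket of $X$ and $uYu^{-1}$ has norm at least $c$ for some $u\in\mathcal F$. Finally, $(g-I)/|g-I|$ lies within $O(|g-I|)$ of a unit vector of $\mathfrak{su}(d)$, and likewise for $h$. ∎

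**Lemma 2.** *If $X,Y\in\mathfrak{su}(d)$ and $\|Y\|\le\|X\|$, then $Y=\sum_{j=1}^{2d-2}(-1)^ju_jXu_j^{-1}$ for some $u_j\in SU(d)$.*

*Proof:* Conjugate $X$ to $i\,\mathrm{diag}(x_1,\dots,x_d)$ with $x_1$ largest and $x_2$ smallest. Since the trace is zero, $x_1-x_2\ge\|X\|$. If $r$ rotates the first two coordinates through an angle $\phi$, then
$$rXr^{-1}-r^{-1}Xr=i(x_1-x_2)\sin(2\phi)\,(E_{12}+E_{21}).$$
So every element with spectrum $(iy,-iy,0,\dots,0)$ and $|y|\le\|X\|$ is a difference of two conjugates of $X$. In its own eigenbasis, $Y=\sum_{a<d}iy_a(E_{aa}-E_{dd})$ is a sum of $d-1$ such elements. ∎

Call a function $F$ with $F(1)=1$ a *step bound* if, for some $\kappa>0$ and all large integers $t$, a word of length $O(F(t))$ and depth in $[\kappa t,t]$ can be found in time $\mathrm{poly}(t)$.

**Lemma 3.** *Given a step bound $F$, every $U\in SU(d)$ can be approximated within $2^{-n}$ in time $\mathrm{poly}(n)$, by a word of length*

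*(a) $O(F(n))$, if $F$ is polynomially bounded and $F(t)/t^\beta$ is nondecreasing for some $\beta>1$;*

*(b) $n\,2^{O(\sqrt{\log n})}$, if $F(t)=t$.*

*Proof:* We first construct words $s_t$ of length $O(F(t))$ with $\nu(s_t)\ge C_0$ and $\nu(s_t)=t+O(\log(t+1))$. For bounded $t$, one fixed word serves.

For large $t$, take a word $r_1$ of length $O(F(t))$ and depth $v$ with $\kappa t/9\le v\le t/8$. Form $r_{i+1}=[r_i,ur_1u^{-1}]$, choosing $u$ each time by Lemma 1. Each commutator adds $v+O(1)$ to the depth. After boundedly many of them we have a word $r$ of length $O(F(t))$ and depth in $[3t/4,\,7t/8+C_0]$. Put
$$t'=\lceil t-\nu(r)\rceil\in[1,t/3],\qquad s_t=[r,us_{t'}u^{-1}].$$
The error in depth grows by $O(1)$ at each of the $O(\log t)$ levels of this recursion. The length of $s_t$ is twice that of $s_{t'}$ plus $O(F(t))$. Since $F(t')\le F(t)/3$, it is $O(F(t))$.

Now we approximate $U$. For bounded $n$ we use a fixed net. For large $n$, let $h=h(n)\le n/5$ be an integer with $h/\log n\to\infty$, specified below. Recursively find $w$ with $|w-U|\le2^{-(n-h)}$. Let $s=s_{n-\lceil3h/2\rceil}$, so that
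$$n-2h\le\nu(s)\le n-4h/3.$$
Write $s=e^X$ and $w^{-1}U=e^Y$ with $X,Y$ small. Then $\|Y\|\le\|X\|$. Take $u_j$ from Lemma 2, recursively find words $w_j$ with $|w_j-u_j|\le2^{-3h}$, and output
$$w\prod_{j=1}^{2d-2}w_j\,s^{(-1)^j}w_j^{-1}.$$
The product over $j$ is $I+Y+O(2^{-3h}|X|+|X|^2)$, while $w^{-1}U=I+Y+O(|X|^2)$. The error is therefore $O(2^{-n-h}+2^{-2n+4h})$, which is below $2^{-n}$ for large $n$. The worst-case output length $\Lambda$ satisfies
$$\Lambda(n)\le\Lambda(n-h)+4d\,\Lambda(3h)+C_1F(n).\tag{1}$$

(a) Fix $0<\theta\le1/10$ with $4d(4\theta)^\beta\le\theta/2$, and let $h=\lceil\theta n\rceil$. If $\Lambda\le KF$ below $n$, then (1) gives
$$\Lambda(n)\le\big(K(1-\theta)+K\theta/2+C_1\big)F(n).$$
The induction closes for any $K\ge2C_1/\theta$ that covers the base cases.

(b) Let $h=\lceil n2^{-\sqrt{\log n}}\rceil$ and $f(n)=(24d)^{4\sqrt{\log n}}$. For large $n$ we have $\sqrt{\log3h}\le\sqrt{\log n}-1/4$, so $f(3h)\le f(n)/(24d)$. Also $hf(n)\ge n$. If $\Lambda(t)\le Ktf(t)$ for $t<n$, then
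$$\Lambda(n)\le K(n-h)f(n)+\tfrac12Khf(n)+C_1n\le Knf(n),$$
provided that $K\ge2C_1$.

The number of recursive calls obeys an inequality of the form (1), so it is polynomial. Each call works with $d\times d$ matrices to $O(n)$ bits. All depths are $O(n)$ and are needed only up to an additive constant. In Lemma 2 it suffices to diagonalize up to an off-diagonal remainder $O(2^{-2n})$, which takes $O(n)$ Jacobi rotations and needs no eigenvalue gap. The total time is polynomial. ∎

### 3.2 Steps from a phase symmetry

The iterations below have known antecedents. The map $B\mapsto BRB^{-1}$ is classical in the theory of Kleinian groups [20]. Sequences of odd order were studied by Grover [21], Reichardt [22], Yoder, Low and Chuang [23], and Griffin and Cui [24]. Our trace argument is modeled on Chambers' formula [25]. These iterations converge only to special gates. We use their *errors* as steps toward arbitrary targets.

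*Proof of Theorem 1:* By Lemma 3(b), it suffices to show that $F(t)=t$ is a step bound.

After replacing $R$ by a power, we may assume that $\zeta$ has order 4, or order $2L$ with $L\ge3$ odd. Replacing $R$ by $\zeta R^{-1}$ exchanges $P$ and $I-P$, so we may also assume $r=\mathrm{rank}\,P\le d/2$. For $\xi\in\langle\zeta\rangle$, the matrix $R_\xi=I+(\xi-1)P$ is a power of $R$. Put $Z=R_{-1}$.

We temporarily allow $R$ as a letter. If the powers of $R$ in a word multiply to $I$, the word is a product of elements $R^jgR^{-j}$, one for each of its letters $g\in G$. These are finitely many fixed elements of $\Gamma$. So the word can be rewritten over $G$, with length proportional to its number of letters from $G$.

By the cosine–sine decomposition, every unitary $B$ can be written as
$$B=V\,(U_{\theta_1}\oplus\dots\oplus U_{\theta_r}\oplus I)\,W,\qquad U_\theta=\begin{pmatrix}\cos\theta&-\sin\theta\\ \sin\theta&\cos\theta\end{pmatrix},\quad\theta_a\in[0,\pi/2].$$
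Here $V,W$ are unitaries commuting with $P$. The projection $P$ acts as $\mathrm{diag}(1,0)$ on each $2\times2$ block and as zero on the last summand. The numbers $\cos\theta_a$ are the singular values of $PBP$ on the range of $P$.

Define $s(B)=(BZB^{-1}Z)^4$. If $B$ is a word in $G$ and $R$, the powers of $R$ in $s(B)$ multiply to $I$. On each block $ZU_\theta^{-1}Z=U_\theta$, so $s(B)$ is conjugate to $\bigoplus_aU_{8\theta_a}\oplus I$. Hence
$$\|s(B)-I\|=2\max_a|\sin4\theta_a|.\tag{2}$$

*Order 4.* Set $L=2$, $x(B)=\max_a|\cos2\theta_a|$ and $B'=BR_iB^{-1}$, where $i=\sqrt{-1}$. The upper left entry of $U_\theta\,\mathrm{diag}(i,1)\,U_\theta^{-1}$ is $i\cos^2\theta+\sin^2\theta$. The angles of $B'$ therefore satisfy $\cos^2\theta'=\cos^4\theta+\sin^4\theta$, that is, $\cos2\theta'=\cos^22\theta$. So $x(B')=x(B)^2$.

*Order $2L$.* Set $\omega=e^{2\pi i/L}$, $x(B)=\max_a\cos\theta_a$ and
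$$B'=B_0\,R_{\omega^2}\,B_1\,R_{\omega^4}\cdots R_{\omega^{2(L-1)}}\,B_{L-1},$$
where $B_j=B$ for even $j$ and $B_j=ZB^{-1}Z$ for odd $j$. The interior factors $V,W$ cancel. Up to a phase, each block becomes
$$Q=U_\theta\Delta U_\theta\Delta^2\cdots\Delta^{L-1}U_\theta\in SU(2),\qquad\Delta=\mathrm{diag}(\omega,\omega^{-1}).$$
Consider the Laurent polynomial
$$f(z)=\mathrm{tr}\prod_{j=0}^{L-1}\big(\mathrm{diag}(z\omega^j,z^{-1}\omega^{-j})\,U_\theta\big).$$
Its exponents are odd and lie in $[-L,L]$. Cyclicity of the trace gives $f(\omega z)=f(z)$, so only $z^{\pm L}$ occur. Both have coefficient $\cos^L\theta$. Thus $2\,\mathrm{Re}\,Q_{11}=f(1)=2\cos^L\theta$. Since $\Delta^L=I$, we also have $ZQ^{-1}Z=Q$, so $Q_{11}$ is real. Hence $Q_{11}=\cos^L\theta$ and $x(B')=x(B)^L$.

In both cases $B'$ uses $L$ copies of $B^{\pm1}$, and (2) gives $\|s(B)-I\|=\Theta(x(B))$ when $x(B)\le1/2$. By density, choose $B\in\Gamma$ with $1/4<x(B)<1/2$. Iterating $j$ times and then applying $s$ gives a word over $G$ of length $O(L^j)$ and depth between $L^j-O(1)$ and $2L^j+O(1)$. So $F(t)=t$ is a step bound. ∎

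### 3.3 Steps from seeds

The next lemma uses the recursions of Elkasapy [10] and Yehuda [5]. We need two-sided estimates that are uniform in the starting word and in the number of iterations.

**Lemma 4.** *There is a constant $C_2$ with the following property. From a word $s$ of length $\ell$ and finite depth $v\ge C_2$, one can construct for each $j\ge0$ a word of length $O(2^j\ell)$ and depth in $[\lambda^jv/C_2,\ C_2\lambda^jv]$.*

*Proof:* We use an elementary growth estimate. Let $H$ be a nonnegative matrix with a positive eigenvector $\mathbf r$ of eigenvalue $\lambda>1$, and suppose $\mathbf v_{j+1}=H\mathbf v_j+O(1)$. For some constant $C$, the bounds $c\,\mathbf r\le\mathbf v_j\le c'\mathbf r$ imply
$$(\lambda c-C)\,\mathbf r\le\mathbf v_{j+1}\le(\lambda c'+C)\,\mathbf r.$$
So if all entries of $\mathbf v_0$ are $\Theta(v)$ and $v$ is large, all entries of $\mathbf v_j$ are $\Theta(\lambda^jv)$.

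Choose $u$ by Lemma 1 with $g=h=s$.

*Case $d\ge3$.* Set
$$a_0=s,\quad b_0=s\,usu^{-1},\qquad a_{j+1}=a_j^{-1}b_j,\quad b_{j+1}=b_ja_j^{-1}.$$
The lengths are $O(2^j\ell)$, and $a_1=usu^{-1}$ and $a_{j+2}=a_{j+1}^{-1}a_ja_{j+1}a_j^{-1}$. Put $A_j=a_j-I$, $e_j=|A_j|$ and $K_j=A_jA_{j+1}-A_{j+1}A_j$. Then
$$A_{j+2}=a_{j+1}^{-1}K_ja_j^{-1},\qquad e_{j+2}=|K_j|\le2e_je_{j+1}.$$
In particular $\sum_je_j=O(2^{-v})$.

For the lower bound, put $\eta_j=e_j+e_{j+1}+e_{j+2}$. Unitarity gives
$$A_{j+2}=-a_{j+2}A_{j+2}^\dagger=-a_{j+2}a_jK_j^\dagger a_{j+1},$$
so $|A_{j+2}+K_j^\dagger|\le\eta_je_{j+2}$. By Cauchy–Schwarz and cyclicity of the trace,
$$e_je_{j+3}\ge|\mathrm{tr}(A_jK_{j+1})|=|\mathrm{tr}(K_jA_{j+2})|\ge(1-\eta_j)\,e_{j+2}^2.$$
The ratios $\gamma_j=e_{j+2}/(e_je_{j+1})$ therefore satisfy $\gamma_{j+1}\ge(1-\eta_j)\gamma_j$. Lemma 1 gives $\gamma_0\ge2^{-C_0}$, so $2^{-C_0-1}\le\gamma_j\le2$ for all $j$ when $v$ is large. Hence $\nu(a_{j+2})=\nu(a_{j+1})+\nu(a_j)+O(1)$, and the growth estimate applies.

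*Case $d=2$.* Regard $a=s$ and $b=usu^{-1}$ as unit quaternions. They are conjugate, so in suitable axes
$$a=c+\sigma\mathbf i+\tau\mathbf j,\qquad b=c+\sigma\mathbf i-\tau\mathbf j.$$
We have $\sigma^2+\tau^2=\Theta(4^{-v})$ and $ab-ba=-4\sigma\tau\mathbf k$. The choice of $u$ therefore forces $|\sigma|,|\tau|=\Theta(2^{-v})$.

Conjugation by $\mathbf i$ exchanges $a$ and $b$, and conjugation by $\mathbf k$ inverts both. Both operations can thus be performed on a word in $a,b$ by changing its letters. Start with $g_0=a^2b$, whose imaginary part is
$$(4c^2-1)\sigma\,\mathbf i+\tau\,\mathbf j-4c\sigma\tau\,\mathbf k.$$
Writing $g_j=r+x\mathbf i+y\mathbf j+z\mathbf k$, define
$$g_{j+1}=\begin{cases}g_j\,\mathbf kg_j\mathbf k^{-1}=1-2z^2+2z\,(y\mathbf i-x\mathbf j+r\mathbf k),&j\text{ even},\\ g_j\,\mathbf ig_j\mathbf i^{-1}=1-2x^2+2x\,(r\mathbf i+z\mathbf j-y\mathbf k),&j\text{ odd}.\end{cases}$$
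Let $\mathbf v_j$ list the negative logarithms of $(|z|,|y|,|x|)$ for even $j$, and of $(|x|,|y|,|z|)$ for odd $j$. As long as $r\ge1/2$, the update is
$$(v_1,v_2,v_3)\mapsto(v_1+v_2,\ v_1+v_3,\ v_1)+O(1).$$
Its matrix has a positive eigenvector with the tribonacci eigenvalue $\lambda$. Since $\mathbf v_0=(2v,v,v)+O(1)$, the growth estimate and the bound $r\ge1/2$ follow together by induction. The depth of $g_j$ is the least entry of $\mathbf v_j$, up to $O(1)$. ∎

The pigeonhole principle gives words of length $O(m)$ and depth at least $m$. Such a word may equal $I$, however, or lie so close to $I$ that it is useless at the required precision. We need an upper bound on its depth as well.

Breuillard [12] already derived weak Diophantine properties of dense subgroups from (A) and an effective Nullstellensatz. The next proof follows that strategy and obtains an explicit exponent. The quadratic bound used for almost every pair goes back, for $SO(3)$, to Kaloshin and Rodnianski [26].

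**Lemma 5.** *Let $q=d^2-d+1$. There is $C_3$ such that, for every integer $m\ge1$, some word of length at most $C_3m$ has depth in $[m,C_3m^q]$. One may take $q=1$ for algebraic gates, and $q=2$ if $G$ contains a pair outside a fixed Haar-null set.*

*Proof:* *Choice of a variety.* Choose $a,u\in\Gamma$ and put $b=uau^{-1}$, subject to three conditions:

- $a$ has distinct eigenvalues;
- in an eigenbasis of $a$, no entry of $b$ is zero;
- $[a^J,b^J]\ne I$, with $J$ as in (B).

These conditions are open in $(a,u)$. They can be met in $SU(d)^2$: when $a^J$ has distinct eigenvalues, the last two exclude only finitely many proper analytic sets of $u$. By density they can be met in $\Gamma^2$.

Conjugate $(a,b)$ in $GL_d(\mathbb C)$ to a pair $(\tilde a,\tilde b)$ with $\tilde a$ diagonal and $\tilde b_{1j}=1$ for $j\ge2$. We count the parameters of such pairs. The diagonal matrix has $d-1$, and its conjugacy class has dimension $d^2-d$. Conjugation by diagonal matrices rescales the $d-1$ nonzero entries $b_{1j}$ independently, so the normalization removes $d-1$ parameters. The pair thus lies in a variety over $\mathbb Q$ of dimension $d^2-d$.

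Let $T(x,y)=d-\mathrm{tr}[x^J,y^J]$. A unitary of trace $d$ is the identity, so $T(a,b)\ne0$. Let $V$ be the smallest variety over $\mathbb Q$ containing the point
$$\xi=\big(\tilde a,\ \tilde b,\ 1/T(a,b)\big).$$
It is irreducible over $\mathbb Q$ and has pure dimension $k\le d^2-d$. For algebraic gates, $k=0$.

Every point $(x,y,z)\in V$ satisfies $\det x=\det y=1$ and $zT(x,y)=1$. By (B), the group $\langle x,y\rangle$ is not virtually solvable. By (A), the words of length at most $\ell$ take at least $2^{\lfloor\ell/N\rfloor}$ distinct values at $(x,y)$.

*The near-relations have no common zero.* Partition $SU(d)$ into $2^{O(m)}$ cells of diameter at most $2^{-m}$. Choose $\ell=O(m)$ so that $2^{\lfloor\ell/N\rfloor}$ exceeds the number of cells. Let $\mathcal R$ be the set of words $w$ in the free group $F_2$, of length at most $2\ell$, with $|w(a,b)-I|\le2^{-m}$.

Take any $(x,y,z)\in V$. There are words $w_1,w_2$ of length at most $\ell$ that differ at $(x,y)$ but whose values at $(a,b)$ share a cell. Then $w_1^{-1}w_2$ belongs to $\mathcal R$ and is not $I$ at $(x,y)$.

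Let $p_1,p_2,\dots$ be the entries of the matrices $w(x,y)-I$ for $w\in\mathcal R$, with inverses written as adjugates. These are $2^{O(m)}$ integer polynomials of degree and height $O(m)$. We have just shown that they have no common zero on $V$.

*Reduction to $k+1$ polynomials.* Suppose that integer combinations $f_1,\dots,f_i$ of the $p_j$ cut $V$ down to a nonempty set of dimension at most $k-i$. By Bézout's inequality, this set has $O(m^i)$ irreducible components. Choose a point on each.

Evaluation of $\sum_jc_jp_j$ at any of these points is a nonzero linear form in $(c_j)$. The product of the forms has degree $O(m^i)$, so it is nonzero at an integer vector with entries $O(m^i)$. The corresponding combination $f_{i+1}$ vanishes on no component, and so lowers the dimension. We end with at most $k+1$ combinations, of degree and height $O(m)$, that have no common zero on $V$.

*The depth bound.* Apply (C) and evaluate the resulting identity at $\xi$. This gives
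$$1\le2^{O(m^{k+1})}\max_{w\in\mathcal R}|w(\tilde a,\tilde b)-I|.$$
The fixed conjugation changes norms by a bounded factor. Hence some $w\in\mathcal R$ satisfies $m\le\nu(w(a,b))\le O(m^{k+1})$. This proves the general and algebraic cases.

*Almost every pair.* Parametrize $U(d)^2$, up to a null set, by the Cayley transforms $(I+iH_j)(I-iH_j)^{-1}$ of Hermitian matrices $H_1,H_2$. Restrict their real coordinates to a cube $\Omega$ centered at zero. For a nontrivial $w\in[F_2,F_2]$ of length $\ell$, the function
$$p_w=\big(\det(I+H_1^2)\det(I+H_2^2)\big)^{2\ell}\,|w-I|^2$$
is an integer polynomial of degree $O(\ell)$. It is nonzero because $U(d)$ contains a free group of rank two.

The coefficients of a polynomial of degree $O(\ell)$ are at most $2^{O(\ell)}$ times its supremum on $\Omega$. Therefore $\sup_\Omega p_w\ge2^{-O(\ell)}$. By (D), for a large constant $C$ the set where $\nu(w)>C\ell^2$ has relative volume $O(4^{-\ell})$. There are $O(3^\ell)$ reduced words of length $\ell$. Apply the Borel–Cantelli lemma, discard the null sets $\{p_w=0\}$, and let the cube grow. For almost every pair, $\nu(w)=O(\ell^2)$ for all such $w$.

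Scalars cancel in these words, so the same holds for almost every pair in $SU(d)^2$. The pigeonhole principle, applied in a rank-two free subgroup of $[F_2,F_2]$, gives a nontrivial word of length $O(m)$ and depth at least $m$. Its depth is $O(m^2)$. ∎

*Proof of Theorem 2:* Let $m_0=\lceil C_2\rceil$. For each $m\le\max(m_0,M)$, find a seed as in Lemma 5 by evaluating $2^{O(m)}$ words to $O(m^q)$ bits. Applying the lemma at $m+1$ and enlarging $C_3$ leaves room for rounding. The search takes time $2^{O(M)}$.

Given a large $t$, use the seed with
$$m=\max\big(m_0,\ \lfloor\eta\min(M,t^{1/q})\rfloor\big),$$
where the constant $\eta\in(0,1)$ is small enough that $C_2C_3m^q\le t$. Its depth $v$ lies in $[m,t/C_2]$. Apply Lemma 4 with the largest $j\ge0$ for which $C_2\lambda^jv\le t$. The resulting word has depth in $[t/(\lambda C_2^2),\,t]$ and length
$$O(2^jm)=O\big(m\,(t/v)^\alpha\big)=O\big(t^\alpha/m^{\alpha-1}\big).$$
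Hence, given the table,
$$F(t)=\max\big(t^\alpha/M^{\alpha-1},\ t^\beta\big),\qquad\beta=\alpha-(\alpha-1)/q,$$
is a step bound, with constants independent of $M$. The ratio $F(t)/t^\beta$ is nondecreasing.

If $q>1$, then $\beta>1$, and Lemma 3(a) gives length $O(F(n))=O(n^\alpha/M^{\alpha-1})$. For algebraic gates take $q=1$ and $M=n$. Then $F(t)=t$ at every scale $t\le n$ that the compiler uses, and Lemma 3(b) applies. ∎

### 3.4 Mixing

*Proof of Theorem 3:* Write $\mathcal C(V)$ for the channel $\rho\mapsto V\rho V^\dagger$. Let $\mathcal A$ be the real affine hull of these channels, and let $D$ be its dimension. The exponential map onto $SU(d)$ is surjective. We can therefore fix $X_0,\dots,X_D\in\mathfrak{su}(d)$ with rational coordinates such that the $\mathcal C(e^{X_i})$ are affinely independent.

Fix also a finite weighted unitary 2-design $(c_l,\mu_l)$, with all $\mu_l>0$ and $c_1=I$. This is a distribution whose twirl of any channel equals the Haar twirl. One exists by Carathéodory's theorem and translation. Its defining conditions are semialgebraic over $\mathbb Q$, so it may be taken algebraic. The $c_l$ need not be gates.

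Let $\tau=\eta\varepsilon$ for a small rational constant $\eta>0$, and put $V_{il}=c_le^{\tau X_i}c_l^{-1}$. Then $|V_{il}-I|\le\varepsilon/2$. With the weights $\pi_{il}=\mu_l/(D+1)$, the channels $\mathcal C(V_{il})$ average to the depolarizing channel $\mathcal D_p$, where
$$p=\frac1{D+1}\sum_i\frac{d^2-|\mathrm{tr}\,e^{\tau X_i}|^2}{d^2-1}\le\varepsilon^2.$$
The inequality follows from $\mathrm{Re}\,\mathrm{tr}\,V=d-|V-I|^2/2$.

The determinant of the simplex in $\mathcal A$ with vertices $\mathcal C(e^{\tau X_i})$ is analytic in $\tau$ and nonzero at $\tau=1$. Its modulus is therefore at least $\tau^r$ for some fixed integer $r$ and all small $\tau>0$.

Compile words $w_{il}$ within $\tau^{r+1}$ of $V_{il}U$. This requires $O(n)$ bits of precision, and each word lies within $\varepsilon$ of $U$. Put $\mathcal C_{il}=\mathcal C(w_{il}U^{-1})$. The difference
$$\mathcal E=\mathcal D_p-\sum_{i,l}\pi_{il}\,\mathcal C_{il}$$
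is parallel to $\mathcal A$ and has norm $O(\tau^{r+1})$. The simplex with vertices $\mathcal C_{i1}$ still has determinant at least $\tau^r/2$ in modulus. By Cramer's rule,
$$\mathcal E=\sum_i\delta_i\,\mathcal C_{i1},\qquad\sum_i\delta_i=0,\qquad|\delta_i|=O(\tau).$$
For small $\eta$, adding $\delta_i$ to $\pi_{i1}$ keeps all weights positive. The corrected mixture of the $\mathcal C_{il}$ is exactly $\mathcal D_p$, and composing with $\mathcal C(U)$ gives the claim. The weights solve a linear system of fixed size with condition number $2^{O(n)}$, so they can be computed as stated. ∎

## 4 Comparative Analysis

Table 1 sets the new exponents beside the best earlier ones that come with an efficient compiler for the whole class. SCS [4] states $1.4404\ldots+\delta$ for every row. Each new bound takes polynomial time per target.

**Table 1.** Word-length exponents, truncated to four decimals.

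| Gate set | Earlier exponent | This paper | One-time table cost |
|---|---|---|---|
| Phase symmetry, $d=2$ | $1.1374+\delta$ [5] | $1+o(1)$ | none |
| Phase symmetry, $d\ge3$ | $1.4404+\delta$ [3] | $1+o(1)$ | none |
| Arbitrary, $d=2$ | $1.1374+\delta$ [5] | $1.0916$ | $2^{O(n^{1/3})}$ |
| Arbitrary, $d=3$ | $1.4404+\delta$ [3] | $1.3775$ | $2^{O(n^{1/7})}$ |
| Arbitrary, $d=4$ | $1.4404+\delta$ [3] | $1.4065$ | $2^{O(n^{1/13})}$ |
| Almost every, $d=2$ | $1.1374+\delta$ [5] | $1.0687$ | $2^{O(\sqrt n)}$ |
| Almost every, $d\ge3$ | $1.4404+\delta$ [3] | $1.2202$ | $2^{O(\sqrt n)}$ |
| Algebraic, any $d$ | $\alpha+\delta$ [3, 5] | $1+o(1)$ | $2^{O(n)}$ |

## 5 Discussion

Three limits of these results should be stated. First, for a gate set without a phase symmetry, the smaller exponent depends on the table. The table holds only $O(M^2)$ letters and serves all targets, but we do not know how to build it in polynomial time when $M$ is a power of $n$. If precomputation must also be polynomial, the choice $M=\Theta(\log n)$ gives length $O(n^\alpha/(\log n)^{\alpha-1})$. This improves on $O(n^{\alpha+\delta})$ for every gate set, although its exponent is still $\alpha$.

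Second, Theorem 1 exceeds the counting bound $\Omega(n)$ by a factor $2^{O(\sqrt{\log n})}$, which arises from the recursive aiming in (1). Its constants are not optimized. For Clifford+T itself, number-theoretic synthesis [9] remains the practical choice. The advantage of Theorem 1 is that it is unconditional and allows any additional gates, including transcendental ones.

Third, Theorem 3 concerns synthesis error with ideal gates and makes no claim about hardware noise. Its identity is exact for the real probabilities $\pi_i$. Rounding them to $n'$ bits changes the channel by $O(2^{-n'})$ and does not lengthen any word.

## 6 Conclusion

A phase symmetry brings the Solovay–Kitaev exponent down to its optimal value of one, in deterministic polynomial time and in every fixed dimension. For arbitrary inverse-closed universal gate sets, a table of seeds gives exponents strictly below those of Kuperberg and Yehuda. In both cases the residual error can be made exactly depolarizing. It remains open whether the seeds can be found in polynomial time, and whether every universal gate set admits exponent one.
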